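\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tb}{t_{\mathbf b}}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\RE}{\operatorname{Re}}

\begin{document}
\title{Long-time motion of a rigid body in a Boltzmann gas with Cercignani--Lampis boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A body moving freely through a dilute gas is slowed down by molecular impacts. We study this motion in $\R^3$ for the nonlinear hard-sphere Boltzmann equation with the Cercignani--Lampis (C-L) boundary condition. The body translates and rotates, it need not be convex, and the accommodation coefficients need not be close to the diffuse values. For small data we construct global solutions and prove that every solution decays like $t^{-3/2}$. For a centrally symmetric body we show that the velocity is $\frac23(4\pi Dt)^{-3/2}P+o(t^{-3/2})$, where $P$ is the total momentum and $D$ is the viscosity of the gas. Thus the long-time tail predicted by hydrodynamics holds at every fixed Knudsen number.
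\end{abstract}

\maketitle

\section{Introduction}
We consider a rigid body surrounded by a dilute gas that fills the rest of $\R^3$. At time $t$ the body occupies $\B(t)=y(t)+O(t)\B$, where $y(t)$ is its center of mass and $O(t)\in SO(3)$. With $V$ the velocity and $\omega$ the angular velocity,
\[
\dot y=V,\qquad \dot O=\omega\times O,\qquad U(t,x):=V+\omega\times(x-y).
\]
In $\Omega(t)=\R^3\setminus\B(t)$ the distribution $F(t,x,v)$ of the gas solves
\begin{equation}\label{boltz}
\p_tF+v\cdot\nabla_xF=Q(F,F),
\end{equation}
with the hard-sphere collision operator
\[
Q(F_1,F_2)(v)=\iint_{\R^3\times\mathbb S^2}|(v-u)\cdot\sigma|\,\big[F_1(u')F_2(v')-F_1(u)F_2(v)\big]\dd\sigma\dd u,
\]
where $u'=u-[(u-v)\cdot\sigma]\sigma$ and $v'=v+[(u-v)\cdot\sigma]\sigma$. Far from the body the gas is in the equilibrium $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$.

Let $n$ be the unit normal of $\p\B(t)$ pointing into the gas. The surface has the temperature of $\mu$ and scatters molecules in its own rest frame. For $(v-U)\cdot n>0$,
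\begin{equation}\label{bc}
F(v)\,|(v-U)\cdot n|=\int_{(u-U)\cdot n<0}R(u-U\to v-U)\,F(u)\,|(u-U)\cdot n|\dd u .
\end{equation}
We use the kernel of Cercignani and Lampis \cite{CL}. With $v_\perp=v\cdot n$, $v_\parallel=v-v_\perp n$ and $r_*=r_\parallel(2-r_\parallel)$, it reads
\[
R(u\to v)=\frac{|v_\perp|}{2\pi r_\perp r_*}
\exp\Big(-\frac{v_\perp^2+(1-r_\perp)u_\perp^2}{2r_\perp}-\frac{|v_\parallel-(1-r_\parallel)u_\parallel|^2}{2r_*}\Big)
I_0\Big(\frac{\sqrt{1-r_\perp}\,u_\perp v_\perp}{r_\perp}\Big),
\]
where $I_0$ is the modified Bessel function. Diffuse reflection is the case $r_\perp=r_\parallel=1$. The kernel is normalized and reciprocal:
\begin{equation}\label{recip}
\int_{v\cdot n>0}R(u\to v)\dd v=1,\qquad R(u\to v)\mu(u)|u_\perp|=R(-v\to-u)\mu(v)|v_\perp|.
\end{equation}

The body has mass $m>0$ and inertia tensor $\II_t=O(t)\II O(t)^T$, with $\II$ positive definite. It obeys Newton's laws:
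\begin{equation}\label{newton}
\frac{\dd}{\dd t}\begin{pmatrix}mV\\ \II_t\omega\end{pmatrix}
=-\int_{\p\B(t)}\int_{\R^3}\begin{pmatrix}v\\ (x-y)\times v\end{pmatrix}\big((v-U)\cdot n\big)F\dd v\dd S .
\end{equation}

The rigorous theory of this friction problem has mostly concerned collisionless gases and bodies moving along an axis. In three dimensions the velocity approaches its limit like $t^{-5}$ for specular reflection \cite{CMP} and like $t^{-4}$ for diffuse reflection \cite{ACMP}. See also \cite{CS} and the monograph \cite{BCM}. Koike \cite{Ko} added collisions with a fixed background. For a continuum fluid a slower decay is expected. The $t^{-3/2}$ tail was found by Alder and Wainwright \cite{AW}, and its coefficient was computed from hydrodynamics in \cite{EHL,HML}. Decay estimates for a ball in an incompressible Navier--Stokes fluid were proved in \cite{EMT}.

Much less is known when the gas obeys the Boltzmann equation. Ukai and Asano \cite{UA} treated flow past a fixed convex obstacle. For a freely moving boundary, the closest result we know is that of Chang, Duan and Liu \cite{CDL}. They prove existence, uniqueness and exponential decay for a one-dimensional slab with a movable wall. For the C-L condition on a fixed wall, Chen \cite{C1,C2} developed a local theory for all accommodation coefficients and a steady theory near diffuse reflection. To our knowledge, neither global existence nor the decay law was known for the three-dimensional system \eqref{boltz}, \eqref{bc}, \eqref{newton}.

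Throughout the paper we assume
\begin{equation}\label{assume}
\begin{gathered}
\B\text{ is the closure of a bounded $C^2$ domain},\qquad \R^3\setminus\B\text{ is connected},\\
0<r_\perp\le1,\qquad 0<r_\parallel<2 .
\end{gathered}
\end{equation}
The size of $\B$ is arbitrary, and hence so is the Knudsen number.

We write $F=\mu(1+f)$ and extend $f$ by zero inside the body. Let $\langle\cdot,\cdot\rangle$ be the scalar product of $L^2_\mu=L^2(\R^3,\mu\dd v)$, and let $L^p=L^p(\R^3_x;L^2_\mu)$. We set
\[
W=A+e^{|v|^2/8},\qquad \|f\|_W=\operatorname*{ess\,sup}_{x,v}\frac{|f|}{W}.
\]
The number $A\geq1$ is fixed in Lemma \ref{L:contract} and only affects constants. By a solution we mean a triple $Z=(f,V,\omega)$ with the following properties: $V$ and $\omega$ are locally Lipschitz, $\|f(t)\|_W$ is locally bounded, $f$ is weakly continuous in time, \eqref{boltz} holds in distributions, and the traces satisfy \eqref{bc} and \eqref{newton}. We put $\|Z\|=\|f\|_W+|V|+|\omega|$.

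\subsection{Result of global existence and decay}

\begin{theorem}\label{T:decay}
Assume \eqref{assume}. There are $\e_0,C>0$ with the following property. Suppose $F_0=\mu(1+f_0)\ge0$ and
\[
\E:=|V_0|+|\omega_0|+\|f_0\|_W+\|f_0\|_{L^1}\le\e_0 .
\]
Then \eqref{boltz}, \eqref{bc}, \eqref{newton} has a global solution with these data. Every solution with these data satisfies $F\ge0$ and
\begin{equation}\label{decay}
|V(t)|+|\omega(t)|+\|f(t)\|_W\le C\E(1+t)^{-3/2}.
\end{equation}
In particular the position and the orientation of the body converge as $t\to\infty$.
\end{theorem}

\begin{remark}
The motion of the body determines the gas uniquely (Lemma \ref{L:local}). We do not prove uniqueness for the coupled system, which is why both theorems are stated for every solution. The constants $\e_0$ and $C$ come from a compactness argument and are not explicit.
\end{remark}

\subsection{Result of long-time asymptotics}
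Let $Lf=-\mu^{-1}[Q(\mu,\mu f)+Q(\mu f,\mu)]$. The viscosity of the gas and the total momentum are
\[
D=\langle L^{-1}(v_1v_2),v_1v_2\rangle>0,\qquad P=mV_0+\int_{\Omega(0)}\int_{\R^3}vf_0\,\mu\dd v\dd x .
\]

\begin{theorem}\label{T:tail}
For every global solution in Theorem \ref{T:decay}, $t^{3/2}V(t)$ and $t^{3/2}\omega(t)$ converge as $t\to\infty$. If $\B=-\B$, then
\begin{equation}\label{tail}
\lim_{t\to\infty}t^{3/2}V(t)=\frac23\,\frac{P}{(4\pi D)^{3/2}} .
\end{equation}
\end{theorem}

\begin{remark}
If the gas is initially in equilibrium, \eqref{tail} reads $V(t)\sim\frac{m}{12}(\pi Dt)^{-3/2}V_0$. So the exponent in \eqref{decay} is optimal. The limit in \eqref{tail} is exact although the problem is nonlinear, and it depends neither on the accommodation coefficients nor on the symmetric shape.
\end{remark}

\subsection{Difficulty and proof strategy}
\textbf{Repeated reflections.} A backward characteristic may hit the body many times, because the body is not convex and because it can catch up with molecules it has emitted. Each reflection produces a factor $e^{U\cdot(v-u)}$, which is unbounded however small $U$ is.

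We use the key idea of Chen \cite{C2}, which originates in \cite{C1}. A Gaussian weight can be integrated explicitly against the C-L kernel, and the result is a Gaussian with a smaller exponent. The difference absorbs the extra factors created at each reflection. In \cite{C2} these factors are polynomials caused by differentiation. Here they are caused by the motion of the wall. Adding a large constant to the Gaussian turns the iteration into a one-step contraction. This last device comes from the proof of Harris' theorem in \cite{HM}. Harris' theorem was applied to collisionless C-L gases in \cite{Be}.

\textbf{Decay.} There is no spectral gap. Moreover $f$ may jump across rays tangent to the body, so the motion of the domain is not a small perturbation in $L^\infty$. As in \cite{UA}, we regard the body as a local source for the semigroup on the whole space, whose local decay $t^{-3/2}$ is integrable. We then argue by contradiction. If \eqref{decay} failed, rescaling at large times would give a nonzero bounded ancient solution of the linearized problem around a fixed body. The rescaled solutions cannot vanish in the limit, by the double Duhamel argument of Vidav and Guo \cite{Guo} and by velocity averaging \cite{GLPS}.

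The limit may have infinite energy, so the $H$-theorem does not apply to it directly. We reduce to time-harmonic solutions by Beurling's spectral argument (see \cite[Ch.~VI]{Ka}), and we exclude those by limiting absorption.

\textbf{The tail.} The same rescaling shows that at large times the body sits in a uniform ambient state. The velocity of this state is carried by the shear modes and is determined by momentum conservation. A symmetric body moves with that velocity.

\subsection{Outline}
Section 2 contains the boundary estimate, the facts we quote, and the local theory. We prove Theorem \ref{T:decay} in Section 3 and Theorem \ref{T:tail} in Section 4.

\section{Preliminary}
\subsection{Basic setting}
We write $a\lesssim b$ for $a\le Cb$, and $\langle t\rangle=1+t$. Let $\Gamma(f_1,f_2)=\mu^{-1}Q(\mu f_1,\mu f_2)$. Let $L=\nu-K$, where $\nu\sim1+|v|$ is the collision frequency, and put $\lambda=\frac12\inf\nu$. By \eqref{recip}, $p_n(v,u):=R(-v\to-u)$ is a probability density on $\{u\cdot n<0\}$. Define
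\[
\PP_U\phi(v)=\int_{(u-U)\cdot n<0}p_n(v-U,u-U)\,e^{U\cdot(v-u)}\phi(u)\dd u .
\]
By reciprocity, \eqref{bc} says that $1+f=\PP_U(1+f)$. The equilibrium $\mu$ contributes nothing to \eqref{newton}, because $\int n\dd S=\int(x-y)\times n\dd S=0$.

\begin{definition}
For $\e>0$, problem $(P_\e)$ consists of $\dot y=\e V$, $\dot O=\e\,\omega\times O$ and
\begin{gather}
\p_tf+v\cdot\nabla_xf+Lf=\e\Gamma(f,f)\quad\text{in }\Omega(t),\label{Pa}\\
f=\PP_{\e U}f+\e^{-1}(\PP_{\e U}1-1)\quad\text{on $\p\B(t)$, for }(v-\e U)\cdot n>0,\label{Pb}\\
\frac{\dd}{\dd t}\begin{pmatrix}mV\\ \II_t\omega\end{pmatrix}
=-\int_{\p\B(t)}\int\begin{pmatrix}v\\ (x-y)\times v\end{pmatrix}\big((v-\e U)\cdot n\big)f\mu\dd v\dd S .\label{Pc}
\end{gather}
In $(P_0)$ the body is fixed at $\B$, complex values are allowed, and \eqref{Pb} is replaced by its limit
\begin{equation}\label{P0}
f-U\cdot v=\PP_0(f-U\cdot u).
\end{equation}
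\end{definition}

The original system is $(P_1)$. If $Z$ solves $(P_1)$, then $Z/\e$ solves $(P_\e)$.

The space-time boundary of the body is $C^1$. By Sard's theorem, almost every straight characteristic meets it only transversally. By the area formula, the corresponding measure on the boundary is $|(v-\e U)\cdot n|\dd S\dd v\dd t$. Hence solutions have traces bounded by $W\sup_t\|f\|_W$, and Green's formula holds for $f$ and for $|f|^2$.

For a solution starting at time $t_0$, let
\[
\tb(t,x,v)=\inf\{0<s\le t-t_0:\ x-sv\in\B(t-s)\},\qquad\inf\emptyset=\infty .
\]
With $s_*=\min(\tb,t-t_0)$, equation \eqref{Pa} is equivalent to
\begin{equation}\label{ray}
f(t,x,v)=e^{-\nu s_*}f(t-s_*,x-s_*v,v)+\int_0^{s_*}e^{-\nu s}\big[Kf+\e\Gamma(f,f)\big](t-s,x-sv,v)\dd s .
\end{equation}
We denote by $f_{\rm e}$ the emitted trace, that is, the trace on $(v-\e U)\cdot n>0$. Pointwise statements hold almost everywhere, and suprema are essential suprema where necessary.

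\subsection{Properties of the C-L scattering kernel}
Formula \eqref{gauss} below is the Gaussian integration of \cite{C1,C2}.

\begin{lemma}\label{L:gauss}
For $0\le\gamma<\frac12$,
\begin{equation}\label{gauss}
\int p_n(v,u)e^{\gamma|u|^2}\dd u=\frac{\exp\Big(\gamma\frac{1-r_\perp}{1-2\gamma r_\perp}v_\perp^2+\gamma\frac{1-r_*}{1-2\gamma r_*}|v_\parallel|^2\Big)}{(1-2\gamma r_\perp)(1-2\gamma r_*)} .
\end{equation}
Moreover there are $\vartheta\in(0,1)$ and $C_0$ such that, for $|U|\le1$ and $\gamma\in[\frac18,\frac16]$,
\begin{equation}\label{moving}
\begin{gathered}
\PP_Ue^{\gamma|\cdot|^2}\le C_0e^{\vartheta\gamma|v|^2},\\
\int p_n(v-U,u-U)\,|e^{U\cdot(v-u)}-1|\dd u\le C_0|U|e^{\vartheta|v|^2/8}.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
A Gaussian vector $X$ in $\R^2$ with mean $a$ and covariance $r\,\mathrm{Id}$ satisfies
\[
\mathbb Ee^{\gamma|X|^2}=(1-2\gamma r)^{-1}e^{\gamma|a|^2/(1-2\gamma r)}.
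\]
Under $p_n(v,\cdot)$, the variable $u_\parallel$ is such a vector with $r=r_*$ and $|a|^2=(1-r_*)|v_\parallel|^2$. The independent variable $|u_\perp|$ is the modulus of such a vector with $r=r_\perp$ and $|a|^2=(1-r_\perp)v_\perp^2$. This gives \eqref{gauss}.

Let $r=\min(r_\perp,r_*)$ and $\rho=\frac{1-r}{1-r/2}<1$. For $\gamma\le\frac14$, the right side of \eqref{gauss} is at most $4e^{\rho\gamma|v|^2}$. For every $\beta>0$,
\[
(1+|v-u|)e^{|v-u|}e^{\gamma|u|^2}\le C_\beta e^{\beta|v|^2}e^{(\gamma+\beta)|u-U|^2}.
\]
Also $|e^{U\cdot(v-u)}-1|\le|U||v-u|e^{|v-u|}$. Taking $\beta$ small gives \eqref{moving} for any fixed $\vartheta\in(\rho,1)$.
\end{proof}

\begin{lemma}\label{L:contract}
There are $A\ge1$, $q<1$ and $\delta_0>0$ with the following property. Suppose all points of the body move with speed at most $\delta_0$, and let $U$ be the velocity of $x\in\p\B(t)$. Then for $\gamma\in[\frac18,\frac16]$ and $W_\gamma=A+e^{\gamma|v|^2}$,
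\begin{equation}\label{contract}
\PP_U\big[e^{-\lambda\tb(t,x,\cdot)}W_\gamma\big]\le qW_\gamma .
\end{equation}
\end{lemma}

\begin{proof}
Let $\pi(v)=\int p_n(v-U,u-U)(1-e^{-\lambda\tb})\dd u\ge0$. If $C_0A\delta_0\le1$, then \eqref{moving} bounds the left side of \eqref{contract} by
\begin{equation}\label{c1}
(C_0+1)e^{\vartheta\gamma|v|^2}+A-A\pi(v).
\end{equation}
Choose $M$ so that $(C_0+1)e^{\vartheta\gamma|v|^2}\le\frac12e^{\gamma|v|^2}$ for $|v|\ge M$.

Since $\p\B$ is $C^2$, there is $s_0>0$ such that $\operatorname{dist}(x-su,\B(t))\ge s/2$ whenever $|u+n|\le\frac14$ and $s\le s_0$. If $\delta_0\le\frac14$, these velocities have $\tb\ge s_0$. On them $p_n(v-U,u-U)$ is bounded below for $|v|\le M$. Hence $\pi\ge\pi_0>0$ on $\{|v|\le M\}$, with $\pi_0$ independent of $A$ and $\delta_0$.

Choose $A$ with $A\pi_0\ge(C_0+1)e^{M^2/6}$, and then choose $\delta_0$. For all $v$, \eqref{c1} is at most $A+\frac12e^{\gamma|v|^2}$. So \eqref{contract} holds with $q=(A+\frac12)/(A+1)$.
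\end{proof}

\subsection{Properties of the collision operator and the semigroup}
The operator $L$ is self-adjoint and nonnegative on $L^2_\mu$, and $K$ is bounded there. The kernel of $L$ is $\operatorname{span}\{1,v,|v|^2\}$. We denote by $\mathbf P$ the orthogonal projection onto it, so that $\mathbf P\Gamma(f,f)=0$.

\begin{lemma}\label{L:coll}
Let $\gamma\in[\frac18,\frac16]$. We have $Kf=\int k(v,u)f(u)\dd u$, where $v\mapsto k(v,\cdot)W$ is continuous into $L^1(\R^3)$ and
\begin{equation}\label{k}
\int|k(v,u)|e^{\gamma|u|^2}\dd u\lesssim(1+|v|)^{-1}e^{\gamma|v|^2}.
\end{equation}
If $|f_1|,|f_2|\le e^{\gamma|v|^2}$, the gain and loss parts of $\Gamma(f_1,f_2)$ are $O(\nu e^{\gamma|v|^2})$. At each $x$,
\begin{equation}\label{gamma}
\|\Gamma(f,f)\|_{L^2_\mu}\lesssim\|f\|_{L^2_\mu}^{3/2}\|f\|_W^{1/2}\lesssim\|f\|_{L^2_\mu}\|f\|_W .
\end{equation}
\end{lemma}

\begin{proof}
The statements on $k$ follow from Grad's formula. Estimate \eqref{k} is \cite[Lemma 3]{Guo}, after conjugation by $\sqrt\mu$. The pointwise bound on $\Gamma$ follows from $|u'|^2+|v'|^2=|u|^2+|v|^2$.

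By Cauchy--Schwarz, the square of the gain part is at most
\[
\nu(v)\iint|(v-u)\cdot\sigma|\,\mu(u)\,|f(u')f(v')|^2\dd\sigma\dd u .
\]
Integrating against $\mu(v)$ and exchanging primed and unprimed variables gives the bound $C\|f\|^2_{L^2_\mu}\|\nu f\|^2_{L^2_\mu}$. The loss part obeys the same bound. Finally,
\[
\|\nu f\|_{L^2_\mu}^2\le\|f\|_{L^2_\mu}\|\nu^2f\|_{L^2_\mu}\lesssim\|f\|_{L^2_\mu}\|f\|_W.\qedhere
\]
\end{proof}

Let $G(t)$ be the contraction semigroup generated by $-v\cdot\nabla_x-L$ on $L^2$, in the whole space. We quote its spectral decomposition.

\begin{lemma}[\cite{EP}; \cite{UY}, Chapter 2]\label{L:spec}
There are $\xi_0,c>0$ such that, in the operator norm of $L^2_\mu$,
\[
e^{-t(iv\cdot\xi+L)}=\mathbf 1_{|\xi|\le\xi_0}\sum_{j=-1}^{2}e^{t\lambda_j(|\xi|)}P_j(\xi)+O(e^{-ct}).
\]
For $|\xi|\le\xi_0$ we have $\RE\lambda_j\le-c|\xi|^2$ and
\[
\lambda_j=ic_j|\xi|-d_j|\xi|^2+O(|\xi|^3),\qquad P_j(\xi)=P_j^0(\xi/|\xi|)+O(|\xi|).
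\]
Here $d_j>0$, $d_2=D$, $c_{\pm1}=\pm\sqrt{5/3}$ and $c_0=c_2=0$. The $P_j^0$ are mutually orthogonal projections with sum $\mathbf P$. The range of $P_0^0$ is spanned by $|v|^2-5$, and the range of $P_2^0$ is $\{b\cdot v:\ b\perp\xi\}$.
\end{lemma}

Let $\|h\|_{\ul}=\sup_{x_0}\|\mathbf 1_{|x-x_0|<1}h\|_{L^2}$. Lemma \ref{L:spec} and the Hausdorff--Young inequality give, for $1\le p\le2$,
\begin{align}
\|G(t)h\|_{\ul}&\lesssim\langle t\rangle^{-\frac3{2p}-\frac\ell2}\|h\|_{L^p}+e^{-ct}\|h\|_{L^2},\label{Gul}\\
\|G(t)h\|_{L^2}&\lesssim\langle t\rangle^{-\frac32(\frac1p-\frac12)-\frac\ell2}\|h\|_{L^p}+e^{-ct}\|h\|_{L^2}.\label{G2}
\end{align}
These hold with $\ell=0$ in general, and with $\ell=1$ if $\mathbf Ph=0$.

\subsection{Weak limits and local solutions}
We identify $\p\B(t)$ with $\p\B$ through the rigid motion.

\begin{lemma}\label{L:weak}
Let $\e_j\to\e\geq0$. Let the continuous motions $(V_j,\omega_j)$ converge locally uniformly, and let the positions converge at one time. Let $f_j$ solve \eqref{Pa}--\eqref{Pb} for these motions, with $\|f_j(t)\|_W$ uniformly bounded.

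Then along a subsequence $f_j$ and its traces converge weak-$*$ to a solution for the limiting motion and to its traces. The right sides of \eqref{Pc} converge weak-$*$. If $\phi W\in L^1(\R^3)$, then $\int f_j\phi\dd v$ converges in $L^1_{\rm loc}$ with respect to $(t,x)$.
\end{lemma}

\begin{proof}
Extract weak-$*$ limits of $f_j$ and of the traces. On compact subsets of the limiting gas region, $(\p_t+v\cdot\nabla_x)f_j$ is $O(\nu W)$. So the velocity averages converge strongly there, by the averaging lemma \cite{GLPS}. Inside the limiting body they vanish for large $j$, and a thin neighborhood of its boundary has small measure. This proves the last assertion.

Tested against a function of $v$, the term $\Gamma(f_j,f_j)$ is an integral of $f_j(u)f_j(v)$ against a continuous kernel. Approximating that kernel by sums of products shows that $\Gamma(f_j,f_j)$ converges weakly. We can therefore pass to the limit in Green's formula. This gives the equation, the convergence at each time, and the identification of the traces.

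In the tested form of \eqref{Pb}, and in \eqref{Pc}, the traces are integrated against functions that converge in $L^1$ with weight $W$. The inhomogeneous term of \eqref{Pb} converges by dominated convergence.
\end{proof}

\begin{lemma}\label{L:local}
There are $\tau,\delta_1,C_1>0$ such that, if $\|Z(t_0)\|\le\delta_1$, then $(P_1)$ has a solution on $[t_0,t_0+\tau]$. On this interval every solution satisfies $\|Z(t)\|\le C_1\|Z(t_0)\|$, is determined by its motion, and preserves the inequality $1+f\ge0$.
\end{lemma}

\begin{proof}
Take $t_0=0$ and fix $a>0$ with $\|Z(0)\|\le a\le\delta_1$.

\textbf{Step 1.} Prescribe a continuous motion with $|V|+|\omega|\le2a$. Given $(g,g_{\rm e})$, define $f$ by \eqref{ray} with emitted values $g_{\rm e}$ and source $Kg+\Gamma(g,g)$. Then define $f_{\rm e}$ by \eqref{Pb}. Let $[\,\cdot\,]$ denote the supremum of $|\cdot|/W$ over $0\le t\le\tau$. Lemmas \ref{L:gauss}--\ref{L:coll} give
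\[
[f]\le[g_{\rm e}]+C(a+\tau[g]+[g]^2),\qquad [f_{\rm e}]\le q[g_{\rm e}]+C(a+\tau[g]+[g]^2).
\]
Differences satisfy the corresponding Lipschitz bounds. Use the norm $[f_{\rm e}]+\frac{1-q}2[f]$. For small $\tau$ and $\delta_1$, the map is a contraction of a ball of radius $Ca$. We obtain a solution of \eqref{Pa}--\eqref{Pb} with $[f]\le Ca$.

\textbf{Step 2.} Let $d$ be the difference of two bounded solutions for this motion, not necessarily small. We use a time-dependent exponent:
\[
W^t=e^{\kappa t}W_{1/8+\kappa t},\qquad 0\le t\le\frac1{24\kappa}.
\]
This weight increases with $t$ and satisfies $\int_0^t\nu W^s\dd s\lesssim\kappa^{-1}W^t$. Let $[\,\cdot\,]'$ be the supremum of $|\cdot|/W^t$. The source in the equation for $d$ is at most $C'\nu W^t[d]'$, where $C'$ depends on the two solutions but not on $\kappa$. By \eqref{ray} and \eqref{contract},
\[
[d]'\le[d_{\rm e}]'+CC'\kappa^{-1}[d]',\qquad[d_{\rm e}]'\le q[d_{\rm e}]'+CC'\kappa^{-1}[d]'.
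\]
For large $\kappa$ this gives $d=0$. Repeating the argument covers $[0,\tau]$.

Now let $z$ be the negative part of $1+f$. It satisfies $z_{\rm e}\le\PP_Uz$. It also satisfies $(\p_t+v\cdot\nabla_x+\nu)z\le C'\nu W^t[z]'$, because the gain term of two nonnegative functions is nonnegative. So the same two inequalities hold for $z$, and $z(0)=0$ implies $z=0$.

\textbf{Step 3.} Insert the solution of Step 1 into \eqref{Pc}, and write the second equation as $\II_t\dot\omega=\text{torque}-\omega\times\II_t\omega$. Integration gives a new motion with Lipschitz constant at most $C_2a$. Take $\tau\le1/(2C_2)$.

The motions with the given initial value and this Lipschitz bound form a compact convex set, which is mapped into itself. The map is continuous by Lemma \ref{L:weak} and Step 2. Schauder's theorem gives a solution.

Finally consider any solution. As long as $|V|+|\omega|\le2a$, its gas component is that of Step 1, and hence $|V|+|\omega|\le\frac32a$. By continuity this holds on all of $[0,\tau]$. Thus $\|Z(t)\|\le C_1a$, and we let $a$ decrease to $\|Z(0)\|$.
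\end{proof}

\section{Decay estimate of the coupled system}
For a solution of $(P_1)$ on $[0,T]$, let
\[
N=N(T)=\sup_{0\le t\le T}\langle t\rangle^{3/2}\|Z(t)\|.
\]
Theorem \ref{T:decay} will follow from an a priori estimate.

\begin{proposition}\label{P:apriori}
There are $\delta_*,C_*>0$, independent of $T$, such that $N\le\delta_*$ implies $N\le C_*\E$.
\end{proposition}

Let $R_0=1+\max_{\B}|x|$. Fix a smooth radial function $0\le\zeta\le1$ with $\zeta=0$ for $|x|\le R_0$ and $\zeta=1$ for $|x|\ge R_0+1$. Define
\[
S[f]=(v\cdot\nabla\zeta)f,\qquad\text{so that}\qquad\|S[f]\|_{L^1}+\|S[f]\|_{L^2}\lesssim\|f\|_W .
\]
The center of the body travels a distance at most $2N$. If $N$ is small and the origin is placed at $y(t)$ for some $t$, or at $\lim y(t)$, the body therefore stays inside $\{|x|<R_0\}$. We always use such coordinates.

\begin{lemma}\label{L:far}
If $N$ is small enough, then
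\begin{equation}\label{far}
\begin{gathered}
\zeta f(t)=G(t)(\zeta f_0)+\int_0^tG(t-s)S[f(s)]\dd s+\mathcal N(t),\\
\|\mathcal N(t)\|_{\ul}\lesssim(\E+N)^2\langle t\rangle^{-13/8}.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
In the whole space,
\[
(\p_t+v\cdot\nabla_x+L)(\zeta f)=S[f]+\zeta\Gamma(f,f).
\]
Multiply by $e^{-\eta\sqrt{1+|x|^2}}\zeta f$ and integrate. For small $\eta$, the derivative of the weight is absorbed by $\nu$. By \eqref{gamma} and Gronwall's inequality we get a bound independent of $\eta$, so $f\in L^\infty(0,T;L^2)$. Hence the identity in \eqref{far} holds with
\[
\mathcal N(t)=\int_0^tG(t-s)\,\zeta\Gamma(f,f)(s)\dd s .
\]

Let $N_2=\sup_t\langle t\rangle^{1/2}\|f(t)\|_{L^2}$. By \eqref{gamma}, $\|\Gamma(f,f)\|_{L^2}\lesssim NN_2\langle t\rangle^{-2}$. Apply \eqref{G2} with $(p,\ell)=(1,0)$ to the first two terms of \eqref{far}, and with $(p,\ell)=(2,1)$ to $\mathcal N$. This gives $N_2\lesssim\E+N+NN_2$, and so $N_2\lesssim\E+N$. Now \eqref{gamma} yields
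\[
\|\Gamma(f,f)\|_{L^2}\lesssim(\E+N)^2\langle t\rangle^{-2},\qquad\|\Gamma(f,f)\|_{L^{4/3}}\lesssim(\E+N)^2\langle t\rangle^{-3/2}.
\]
Use \eqref{Gul} with $\ell=1$. For $s\le t/2$ take $p=\frac43$, which gives the kernel $\langle t-s\rangle^{-13/8}$. For $s\ge t/2$ take $p=2$, which gives the integrable kernel $\langle t-s\rangle^{-5/4}$. The bound on $\mathcal N$ follows.
\end{proof}

The next lemma controls the supremum norm by velocity averages. For a solution starting at time $t_0$ and a function $\phi\geq0$ of time, define
\begin{gather*}
\phi^*(t)=\sup_{t_0\le s\le t}e^{-\lambda(t-s)}\phi(s),\\
\mathcal K_M(t)=\sup_{x_0}\int_{\max(t_0,t-M)}^t\int_{|x-x_0|\le M^2}\sup_{|v|\le M}|Kf(s,x,v)|\dd x\dd s .
\end{gather*}

\begin{lemma}\label{L:sup}
Let $Z$ solve $(P_\e)$, $\e\ge0$, with $\e|U|\le\delta_0$ on the body. For every $\eta>0$ there are $M$ and $C_\eta$ such that $\|f(t)\|_W\le C\,\Xi(t)$, where $C$ is independent of $\eta$ and
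\[
\Xi(t)=e^{-\lambda(t-t_0)}\|f(t_0)\|_W+\Big(\eta\|f\|_W+\e\|f\|_W^2+|V|+|\omega|+C_\eta\mathcal K_M\Big)^*(t).
\]
\end{lemma}

\begin{proof}
Note that $\Xi^*=\Xi$. Let $b(t)=\sup|f_{\rm e}(t)|/W$. Since $\nu\ge2\lambda$, \eqref{ray} gives
\begin{equation}\label{split}
\begin{gathered}
|f|\le CW\Xi(t)+e^{-\lambda\tb}Wb^*(t)+J,\\
J(t,x,v)=\int_0^{t-t_0}e^{-\nu s}|Kf|(t-s,x-sv,v)\dd s .
\end{gathered}
\end{equation}
By \eqref{k}, $J\lesssim W\|f\|_W^*$.

Let $\kappa(v,u)$ be either $|k(v,u)|$ or the kernel of $\PP_{\e U}$. We claim that, for suitable $M$ and $C_\eta$,
\begin{equation}\label{avgJ}
\int\kappa(v,u)J(t,x,u)\dd u\lesssim W(v)\,\Xi(t).
\end{equation}
By \eqref{k} and \eqref{moving}, $\int\kappa W\dd u\le\eta W(v)$ for large $|v|$, which proves the claim for those $v$.

For the remaining $v$, the functions $\kappa(v,\cdot)W$ are uniformly integrable and tight. At the cost of $\eta\|f\|_W^*$ we may therefore replace $\kappa$ by $C'_\eta\mathbf 1_{|u|\le M_1}$. At the same cost we may restrict the integral in $J$ to $1/M\le s\le M$, with $M\ge M_1$ large. For such $s$, the change of variables $u\mapsto x-su$ has Jacobian $s^3\ge M^{-3}$. What remains is at most $C'_\eta M^3\mathcal K_M(t)$. This proves \eqref{avgJ}.

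Insert \eqref{split} into \eqref{Pb}. By \eqref{moving}, \eqref{contract} and \eqref{avgJ}, we get $b^*\le qb^*+C\Xi$. Hence $b^*\lesssim\Xi$. Next insert \eqref{split} into $Kf$. By \eqref{avgJ}, $|Kf|\lesssim W\Xi$. Therefore $J\lesssim W\Xi$, and \eqref{split} gives the lemma.
\end{proof}

For a bounded solution on a time interval beginning at $-T\ge-\infty$, define
\[
\mathcal R_T[f](t)=\zeta f(t)-\int_{-T}^tG(t-s)S[f(s)]\dd s .
\]
By \eqref{Gul}, the integral converges in $\|\cdot\|_{\ul}$ even if $T=\infty$.

\begin{definition}
A solution of $(P_0)$ on $(-\infty,0]$ or on $\R$ is called \emph{radiating} if $\sup_t\|Z(t)\|<\infty$ and $\mathcal R_\infty[f]=0$.
\end{definition}

\begin{lemma}\label{L:compact}
Let $Z_j$ solve $(P_{\e_j})$ on $[-T_j,0]$, where $\e_j\to0$, $T_j\to\infty$ and $\sup_{j,t}\|Z_j(t)\|<\infty$. Assume that $(y_j(0),O_j(0))\to(0,\mathrm{Id})$.

\emph{(i)} Along a subsequence, $Z_j$ converges to a bounded solution $Z$ of $(P_0)$ on $(-\infty,0]$. The convergence is weak-$*$ for $f_j$ and locally uniform for $(V_j,\omega_j)$. Moreover $\mathcal R_{T_j}[f_j]\to\mathcal R_\infty[f]$ in distributions.

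\emph{(ii)} If $Z=0$ and $\|\mathcal R_{T_j}[f_j](t)\|_{\ul}\to0$ locally uniformly in $t$, then $\|Z_j(0)\|\to0$.
\end{lemma}

\begin{proof}
By \eqref{Pc}, the motions are uniformly Lipschitz. So (i) follows from Lemma \ref{L:weak} and the integrability of the kernel in \eqref{Gul}.

For (ii), apply Lemma \ref{L:sup} with $t_0=-T_j$ and arbitrary $\eta$. The quantities $\mathcal K_M$ are uniformly bounded, so it suffices to prove that they tend to zero locally uniformly in time. Thus, for any points $x_j$ and any $T$ and $M$, we must show
\begin{equation}\label{Kzero}
\int_{-T}^0\int_{|x-x_j|\le M^2}\sup_{|v|\le M}|Kf_j|\dd x\dd t\to0 .
\end{equation}
The set $\{k(v,\cdot)W:|v|\le M\}$ is compact in $L^1$. By velocity averaging, \eqref{Kzero} therefore follows once $f_j(t,x_j+x,v)$ tends weakly to zero. If $x_j$ is bounded, this is the hypothesis $Z=0$.

Suppose $|x_j|\to\infty$. Let $\phi(x,v)$ be a test function and put $\phi_j=\phi(\cdot-x_j,\cdot)$. With $G^\dagger$ the adjoint semigroup,
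\begin{equation}\label{infty}
(f_j(t),\phi_j)_{L^2}=\int_{-T_j}^t\big(S[f_j(s)],G^\dagger(t-s)\phi_j\big)_{L^2}\dd s+o(1).
\end{equation}
For fixed $s$, the function $G^\dagger(t-s)\phi_j$ is a translate by $x_j$ of a fixed element of $L^2$. The function $S[f_j(s)]$ is bounded in $L^2$ and is supported in $\{|x|\le R_0+1\}$. So the integrand tends to zero. By \eqref{Gul} it is $O(\langle t-s\rangle^{-3/2})$, and dominated convergence concludes the proof.
\end{proof}

\begin{lemma}\label{L:liouville}
Every radiating solution on $(-\infty,0]$ is zero.
\end{lemma}

\begin{proof}
We first derive a local energy inequality for $(P_0)$. By \eqref{P0}, \eqref{recip} and Jensen's inequality,
\[
\int|f-U\cdot v|^2(v\cdot n)\mu\dd v\le0 .
\]
This is the Darroz\`es--Guiraud inequality. The function $|U\cdot v|^2(v\cdot n)$ is odd in $v$, so \eqref{Pc} gives
\begin{align*}
\frac12\int_{\p\B}\int|f|^2(v\cdot n)\mu\dd v\dd S
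&\le\RE\int_{\p\B}\int f\,(\overline U\cdot v)(v\cdot n)\mu\dd v\dd S\\
&=-\frac12\frac{\dd}{\dd t}\big(m|V|^2+\overline\omega\cdot\II\omega\big).
\end{align*}
Multiply \eqref{Pa} by $(1-\zeta^2)\overline f$ and integrate. With
\[
\mathcal H=\int(1-\zeta^2)\|f\|_{L^2_\mu}^2\dd x+m|V|^2+\overline\omega\cdot\II\omega,
\]
we obtain
\begin{equation}\label{energy}
\frac12\frac{\dd\mathcal H}{\dd t}+\int(1-\zeta^2)\langle Lf,f\rangle\dd x+\RE(S[f],\zeta f)_{L^2}\le0 .
\end{equation}

\textbf{Step 1.} \emph{A radiating solution of the form $e^{i\alpha t}(g,V,\omega)$, $\alpha\in\R$, is zero.}

For $\eta>0$ let
\[
h_\eta=\int_0^\infty e^{-(\eta+i\alpha)s}G(s)S[g]\dd s .
\]
Then $h_\eta\in L^2$ solves $(\eta+i\alpha+v\cdot\nabla_x+L)h_\eta=S[g]$, and hence
\[
\int\langle Lh_\eta,h_\eta\rangle\dd x\le\RE(S[g],h_\eta)_{L^2}.
\]
By \eqref{Gul} and the radiation condition, $h_\eta\to\zeta g$ in $\|\cdot\|_{\ul}$ as $\eta\to0$. The form of $L$ is lower semicontinuous, and $S[g]$ has bounded support in $x$. Therefore
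\[
\int\zeta^2\langle Lg,g\rangle\dd x\le\RE(S[g],\zeta g)_{L^2}.
\]
Add this to \eqref{energy}, in which $\mathcal H$ is constant. We get $\int\langle Lg,g\rangle\dd x\le0$. Thus $g=a(x)+b(x)\cdot v+c(x)|v|^2$, and $i\alpha g+v\cdot\nabla_xg=0$ outside $\B$.

The argument for \eqref{infty} shows that $g(x_0+\cdot,\cdot)$ tends weakly to zero as $|x_0|\to\infty$. Recall that $\R^3\setminus\B$ is connected. The cubic terms in $v$ give $\nabla c=0$, so $c=0$. The quadratic terms then say that $b$ is a rigid velocity field, so $b=0$. The linear terms give $\nabla a=0$, so $a=0$.

Now \eqref{P0} reduces to
\[
r_\parallel U_\parallel\cdot v_\parallel+U_\perp\Big(v_\perp+\int p_n(v,u)|u_\perp|\dd u\Big)=0\qquad\text{for all }v_\perp>0 .
\]
Taking $v_\parallel=0$ gives $U_\perp=0$, and then $U_\parallel=0$. So $U=0$ on $\p\B$, which forces $V=\omega=0$.

\textbf{Step 2.} \emph{A radiating solution on $\R$ is zero.}

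Suppose $Z\neq0$. Pairing $Z(t)$ with a suitable test function gives a nonzero bounded function of $t$. Let $\alpha$ belong to the support of its Fourier transform. For each $j$ there is a Schwartz function $\phi_j(t)$ with spectrum in $(\alpha-\frac1j,\alpha+\frac1j)$ and $\phi_j*Z\ne0$. This convolution is again a radiating solution. Normalize it and translate it in time to obtain $Z_j$ with
\[
\sup_t\|Z_j(t)\|=1,\qquad\|Z_j(0)\|\ge\tfrac12 .
\]
Bernstein's inequality gives $\|(\p_t-i\alpha)Z_j\|\lesssim1/j$.

Apply Lemma \ref{L:compact} with $\e_j=0$ and $T_j=j$. By \eqref{Gul}, $\|\mathcal R_j[f_j]\|_{\ul}=O(j^{-1/2})$ on bounded time intervals. So the limit is a nonzero radiating solution with $\p_tZ=i\alpha Z$. This contradicts Step 1.

\textbf{Step 3.} Consider all radiating solutions on $(-\infty,0]$ with $\sup_t\|Z(t)\|\le1$. We claim that there is $T$ such that all of them satisfy $\|Z(t)\|\le\frac12$ for $t\le-T$.

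Otherwise there are such solutions $Z_j$ and times $s_j\to\infty$ with $\|Z_j(-s_j)\|>\frac12$. By Lemmas \ref{L:weak} and \ref{L:compact}, a subsequence of $Z_j(\cdot-s_j)$ converges to a nonzero radiating solution on $\R$. This contradicts Step 2.

Iterating the claim shows that every radiating solution decays exponentially as $t\to-\infty$. Since $G$ is a contraction semigroup, the radiation condition gives $\zeta f(t)\in L^2$, with norm tending to zero as $t\to-\infty$. It also gives
\[
\frac12\frac{\dd}{\dd t}\|\zeta f\|_{L^2}^2\le\RE(S[f],\zeta f)_{L^2}.
\]
Adding \eqref{energy}, we see that $\mathcal H+\|\zeta f\|_{L^2}^2$ is nonincreasing. It is nonnegative and tends to zero at $-\infty$. Hence $Z=0$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{P:apriori}}]
Suppose the proposition is false. Then there are solutions $Z_j$ with $N_j\to0$ and $\E_j/N_j\to0$. Choose $t_j$ with $\langle t_j\rangle^{3/2}\|Z_j(t_j)\|\ge N_j/2$. By Lemma \ref{L:local},
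\[
\frac{\|Z_j(t)\|}{N_j}\le\min\Big\{C_1^{1+t/\tau}\frac{\E_j}{N_j},\ \langle t\rangle^{-3/2}\Big\}.
\]
This forces $t_j\to\infty$. By dominated convergence it also gives
\begin{equation}\label{early}
\frac1{N_j}\int_0^{t_j}\|Z_j(s)\|\dd s\to0 .
\end{equation}

The equations and the norms are invariant under rigid changes of coordinates. So we may assume $y_j(t_j)=0$ and $O_j(t_j)=\mathrm{Id}$. Put
\[
\e_j=N_jt_j^{-3/2},\qquad T_j=t_j/2,\qquad\tilde Z_j(t)=\e_j^{-1}Z_j(t_j+t)\quad\text{for }-T_j\le t\le0 .
\]
Then $\tilde Z_j$ solves $(P_{\e_j})$, it is bounded by $2^{3/2}$, and $\liminf\|\tilde Z_j(0)\|\ge\frac12$. By Lemma \ref{L:far},
\begin{equation}\label{remainder}
\begin{split}
\mathcal R_{T_j}[\tilde f_j](t)=\e_j^{-1}\Big\{&G(t_j+t)(\zeta f_j(0))\\
&+\int_0^{t_j/2}G(t_j+t-s)S[f_j(s)]\dd s+\mathcal N_j(t_j+t)\Big\}.
\end{split}
\end{equation}
For $t\ge-t_j/4$, estimates \eqref{Gul}, \eqref{far} and \eqref{early} give
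\[
\|\mathcal R_{T_j}[\tilde f_j](t)\|_{\ul}\lesssim\frac{\E_j}{N_j}+\frac1{N_j}\int_0^{t_j/2}\|Z_j(s)\|\dd s+N_j\to0 .
\]
By Lemma \ref{L:compact}(i), a subsequence of $\tilde Z_j$ converges to a radiating solution. This solution is zero by Lemma \ref{L:liouville}. Lemma \ref{L:compact}(ii) then gives $\|\tilde Z_j(0)\|\to0$, a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T:decay}}]
We may assume $C_*\ge1$, so that $N(0)\le C_*\E$. Suppose a solution on $[0,T]$ satisfies $N(T)\le C_*\E$. For small $\e_0$, Lemma \ref{L:local} extends it to $[0,T+\tau]$. Every such extension satisfies
\[
N(T+\tau)\le C_1(1+\tau)^{3/2}C_*\E\le\delta_* .
\]
Proposition \ref{P:apriori} improves this to $N(T+\tau)\le C_*\E$. Induction gives a global solution, and it gives \eqref{decay} for every solution. Nonnegativity follows from Lemma \ref{L:local}.
\end{proof}

\section{Long-time asymptotics of the body}
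We first identify the local behavior of the semigroup for large times.

\begin{lemma}\label{L:limit}
There is a bounded linear functional $\theta$ on $L^1$ such that, for $h\in L^1\cap L^2$,
\[
t^{3/2}G(t)h\to\Pi h:=\frac{2}{3(4\pi D)^{3/2}}\Big(\iint u\,h(x,u)\mu(u)\dd u\dd x\Big)\cdot v+\theta(h)(|v|^2-5)
\]
as $t\to\infty$, in $L^2$ on bounded sets of $x$.
\end{lemma}

\begin{proof}
The remainder in Lemma \ref{L:spec} decays exponentially in $L^2$. In the other terms substitute $\xi=\eta/\sqrt t$. Since $\hat h$ is bounded and continuous, dominated convergence shows that the $j$-th term of $t^{3/2}G(t)h$ equals
\[
\frac1{(2\pi)^3}\int e^{ic_j\sqrt t\,|\eta|}e^{-d_j|\eta|^2}P_j^0\Big(\frac{\eta}{|\eta|}\Big)\Big[\int h\dd x\Big]\dd\eta+o(1),
\]
locally uniformly in $x$. For $j=\pm1$ this tends to zero by the Riemann--Lebesgue lemma. The term $j=0$ defines $\theta$. For $j=2$ we use
\[
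\frac1{(2\pi)^3}\int e^{-D|\eta|^2}\Big(\mathrm{Id}-\frac{\eta\otimes\eta}{|\eta|^2}\Big)\dd\eta=\frac{2}{3(4\pi D)^{3/2}}\,\mathrm{Id}.\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T:tail}}]
Choose coordinates in which $y(t)\to0$ and $O(t)\to\mathrm{Id}$. The assertions do not depend on this choice.

\textbf{Step 1.} We compute the momentum delivered to the far field. Test \eqref{Pa} with $(1-\zeta)v$. Collisions conserve momentum, and the boundary term cancels the force in \eqref{Pc}. Hence
\[
\frac{\dd}{\dd t}\Big(mV+\iint(1-\zeta)vf\mu\dd v\dd x\Big)=-\iint vS[f]\mu\dd v\dd x .
\]
By \eqref{decay} we may integrate over $(0,\infty)$. This gives
\[
\iint v\zeta f_0\,\mu\dd v\dd x+\int_0^\infty\iint vS[f(s)]\mu\dd v\dd x\dd s=P .
\]
Consequently, for some $c\in\R$,
\[
\begin{gathered}
\psi:=\Pi(\zeta f_0)+\int_0^\infty\Pi S[f(s)]\dd s=b\cdot v+c(|v|^2-5),\\
\text{where}\quad b=\frac23\frac{P}{(4\pi D)^{3/2}} .
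\end{gathered}
\]

\textbf{Step 2.} Let $t_j\to\infty$, and set $\e_j=t_j^{-3/2}$, $T_j=t_j/2$ and $\tilde Z_j(t)=\e_j^{-1}Z(t_j+t)$. By \eqref{decay}, Lemma \ref{L:compact}(i) applies. So a subsequence converges to a bounded solution $Z^\infty=(f^\infty,V^\infty,\omega^\infty)$ of $(P_0)$.

Consider \eqref{remainder} with $f_j=f$. The nonlinear term is $O(t_j^{-1/8})$. For $t\geq -t_j/4$, the integrand multiplied by $\e_j^{-1}$ is $O(\langle s\rangle^{-3/2})$ in $\|\cdot\|_{\ul}$. By Lemma \ref{L:limit} and dominated convergence,
\begin{equation}\label{ambient}
\mathcal R_\infty[f^\infty]=\psi .
\end{equation}
The difference of two bounded solutions of $(P_0)$ satisfying \eqref{ambient} is radiating. By Lemma \ref{L:liouville}, $Z^\infty$ is therefore independent of the sequence $t_j$. Evaluating at $t=0$, we conclude that
\[
t^{3/2}\big(V(t),\omega(t)\big)\to\big(V^\infty(0),\omega^\infty(0)\big).
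\]

\textbf{Step 3.} The triple $Z^b=(b\cdot v,b,0)$, in which gas and body move together, solves $(P_0)$. The function $h=(\zeta-1)\,b\cdot v$ has bounded support in $x$ and satisfies $(v\cdot\nabla_x+L)h=S[b\cdot v]$. Hence
\[
h=G(T)h+\int_0^TG(s)S[b\cdot v]\dd s .
\]
Letting $T\to\infty$ and using \eqref{Gul} gives $\mathcal R_\infty[b\cdot v]=b\cdot v$. So $Z^\infty-Z^b$ is a bounded solution of $(P_0)$ with $\mathcal R_\infty=c(|v|^2-5)$.

Now assume $\B=-\B$. The inversion
\[
\big(f(t,x,v),V,\omega\big)\mapsto\big(f(t,-x,-v),-V,\omega\big)
\]
preserves $(P_0)$. It commutes with $\mathcal R_\infty$, because $\zeta$ is radial, and it fixes $c(|v|^2-5)$. By Lemma \ref{L:liouville}, it must fix $Z^\infty-Z^b$. Thus $V^\infty-b=-(V^\infty-b)$, which is \eqref{tail}.
\end{proof}

\end{document}
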